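\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage, parskip}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mass}{\mathsf{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ad}{Ad}
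\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\title{HARMONIC FORMS, GAUSSIAN WAVES AND THE THURSTON NORM OF CONGRUENCE HYPERBOLIC $3$-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We turn an inequality of Brock and Dunfield into an asymptotic identity. There is a universal constant $\kappa>0$ such that, in the $\p$-adic congruence towers of closed arithmetic hyperbolic $3$-manifolds with positive first Betti number, all but an exponentially small proportion of cohomology classes satisfy $\pi\|\phi\|_{Th}=(\kappa+o(1))\sqrt{\vol}\,\|\phi\|_{L^2}$. We deduce this from two further theorems. On hyperbolic $3$-manifolds with Cheeger constant bounded below, the Thurston norm per unit volume depends continuously on the local statistics of the harmonic form. In the congruence towers, the normalized Albanese metrics converge to the hyperbolic metric.
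\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation and earlier work}
In this paper hyperbolic $3$-manifolds are closed, connected and oriented, and cohomology has real coefficients unless we say otherwise. The first cohomology of such a manifold $M$ carries two natural norms. The Thurston norm $\|\phi\|_{Th}$ records the least complexity $-\chi$ of a surface dual to $\phi$ \cite{Th2}. The norm $\|\phi\|_{L^2}$ is the $L^2$-norm of the harmonic representative. Mostow rigidity makes both of them topological invariants, and one would like to compute either from the other.

Kronheimer and Mrowka \cite{KM} related the two norms through gauge theory. Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} returned to the problem for congruence covers of an arithmetic manifold. They needed to control the regulators that enter the conjecture of Bergeron and Venkatesh on torsion homology \cite{BV}. Brock and Dunfield sharpened their comparison.

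\begin{theorem}[{\cite[Theorem 1.2]{BD}}]
Every hyperbolic $3$-manifold $M$ and every $\phi\in H^1(M)$ satisfy
\begin{equation}\label{bd}
\frac{\pi}{\sqrt{\vol(M)}}\|\phi\|_{Th}\le\|\phi\|_{L^2}\le\frac{10\pi}{\sqrt{\inj(M)}}\|\phi\|_{Th}.
\end{equation}
\end{theorem}

Han \cite{Han} found a version of \eqref{bd} for cusped manifolds, and proposed to study the ratio
\[
D(\phi)=\frac{\pi\|\phi\|_{Th}}{\sqrt{\vol(M)}\,\|\phi\|_{L^2}}.
\]
He proved that $D<1$, and reported computations of Dunfield and Hirani in which $D$ exceeds $0.99$. In a congruence cover of volume $V$, the two sides of \eqref{bd} differ by a factor $V^{1/2-o(1)}$. We determine the asymptotic value of $D$ for almost every class in a $\p$-adic congruence tower. This value is the same for all such towers.

\subsection{A first look at congruence towers}\label{towers}
Let $F$ be a number field with exactly one complex place. Let $\G$ be the multiplicative group, modulo its center, of a quaternion division algebra over $F$ that ramifies at all real places. Let $K=\prod_vK_v$ be a compact open subgroup of $\G(\A_f)$ such that $\Gamma=\G(F)\cap K$ is torsion-free. Call a prime $\p$ \emph{good} if it is odd, the algebra splits at $\p$, and $K_\p=\mathrm{PGL}_2(\oo)$, where $\oo$ is the ring of integers of $F_\p$. All but finitely many primes are good. For a good prime set
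\[
\Gamma_n=\ker\big(\Gamma\to\mathrm{PGL}_2(\oo/\p^n)\big),\qquad M_n=\Gamma_n\backslash\mathbb{H}^3,\qquad b_n=b_1(M_n).
\]
We call $(M_n)$ a \emph{congruence tower}, and we always assume that $b_n>0$ for some $n$. Large families of examples are given in \cite{Mi,Cl}. We will see that then $b_n\gg\vol(M_n)^{1/3}$.

Three difficulties stand in the way of an asymptotic formula for $D$.
\begin{enumerate}
\item The proof of \eqref{bd} goes through minimal surfaces, whose area determines their Euler characteristic only up to a factor of $2$. We need a comparison that loses nothing.
\item The Thurston norm is a global minimum. A norm-minimizing surface need not resemble a level set of the harmonic form.
\item Hyperbolic $3$-space has no nonzero $L^2$ harmonic $1$-forms. So $b_n=o(\vol(M_n))$ by \cite{Lu}, and the convergence of $M_n$ to $\mathbb{H}^3$ does not tell us what a typical harmonic form looks like.
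\end{enumerate}

\subsection{Main theorem}
Let $\mathbb{P}_n$ be the uniform probability measure on the unit sphere of $(H^1(M_n),\|\cdot\|_{L^2})$.

\begin{theorem}\label{main}
There is a universal constant $\kappa$, with $0<\kappa\le\sqrt{8/(3\pi)}<0.922$, such that for every congruence tower, every $\epsilon>0$ and all large $n$,
\[
\mathbb{P}_n\left\{\phi:\ \left|\frac{\pi\|\phi\|_{Th}}{\sqrt{\vol(M_n)}\,\|\phi\|_{L^2}}-\kappa\right|>\epsilon\right\}\le2e^{-\epsilon^2b_n/9}.
\]
\end{theorem}

Thus the Thurston polytope, suitably rescaled, nearly coincides with the $L^2$-ball in almost every direction. A polytope needs many faces to do this.

\begin{cor}\label{faces}
The Thurston norm ball of $M_n$ has at least $\exp((\kappa^2/2-o(1))b_n)$ top-dimensional faces. For each $\epsilon>0$ there is $c>0$ such that, for large $n$, the inequality $|D-\kappa|\le\epsilon$ holds for every nonzero class in some subspace of dimension at least $cb_n$.
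\end{cor}

\begin{rem}
The ratio $D$ is unchanged by pullback to a finite cover, so the theorem concerns most classes and says nothing about a fixed one. We do not compute $\kappa$, we do not treat cusped manifolds, and we draw no conclusion about torsion growth.
\end{rem}

\subsection{Topology and the local statistics of harmonic forms}
Given $\phi\in H^1(M)$, choose a random oriented orthonormal frame of $M$ and use it to lift the harmonic representative to $\mathbb{H}^3$. The result is a random harmonic $1$-form on $\mathbb{H}^3$. We denote its law by $\mu_\phi$. Weak convergence of these laws is the form of Benjamini--Schramm convergence that Ab\'ert, Bergeron and Le Masson use for eigenfunctions \cite{ABL}. Write $h(M)$ for the Cheeger constant. In Section \ref{thurston} we define a function $\cN$ of such laws and prove the following theorem, which needs no arithmetic.

\begin{theorem}\label{cont}
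Let $M_n$ be any hyperbolic $3$-manifolds with $\inf h(M_n)>0$. Let $\phi_n\in H^1(M_n)$ satisfy $\|\phi_n\|_{L^2}^2=O(\vol(M_n))$, and suppose that $\mu_{\phi_n}\to\mu$ weakly. Then
\[
\lim_{n\to\infty}\frac{\|\phi_n\|_{Th}}{\vol(M_n)}=\cN(\mu).
\]
Moreover, $\cN(\mu)>0$ unless $\mu$ is concentrated on the zero form.
\end{theorem}

This is an analogue for the Thurston norm of L\"uck's approximation theorem \cite{Lu}, and it removes the first two difficulties. We replace minimal surfaces by the smeared cycles of Gromov and Thurston, and we use Gabai's identification of the Thurston norm with half the Gromov norm.

\subsection{Geometry and the Bergman kernel of harmonic forms}
Let $\alpha_1,\dots,\alpha_{b_n}$ be a basis of harmonic $1$-forms on $M_n$ that is orthonormal for the volume measure normalized to total mass one. For tangent vectors $\xi,\zeta$ of $\mathbb{H}^3$, the \emph{Bergman kernel} is
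\[
\beta_n(\xi,\zeta)=\frac1{b_n}\sum_i\alpha_i(\xi)\alpha_i(\zeta).
\]
On the diagonal it is a multiple of the metric pulled back from the Albanese torus.

\begin{theorem}\label{kazhdan}
In every congruence tower, $\beta_n$ converges to the universal kernel $\beta$ of Section \ref{wave}, uniformly on pairs of unit vectors at bounded distance. In particular, $\frac{3}{b_n}\sum_i\alpha_i^2$ converges uniformly to the hyperbolic metric.
\end{theorem}

For Riemann surfaces the corresponding statement is Kazhdan's theorem \cite{Ka,Rh}. Its proof compares with the $L^2$ harmonic forms of the disk, and is unavailable here. We use triple product $L$-functions. Our local analysis is in the spirit of Nelson, Pitale and Saha \cite{NPS} and Nelson \cite{Ne}. The use of zero density estimates to obtain equidistribution with few exceptions follows Humphries and Thorner \cite{HT,HT2}. The additional point is that the exceptions cannot make up a positive proportion of $H^1$. Indeed, a highly ramified cohomological form has many Galois conjugates, a phenomenon studied by Shin and Templier \cite{ST}.

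\section{Harmonic Forms and Their Local Statistics}
\subsection{Basic definitions}
Put $X=\mathbb{H}^3$ and $G=\mathrm{PGL}_2(\C)$, and fix $o\in X$. Normalize Haar measure on $G$ so that it projects to the volume of $X$. In Sections 2 and 3, $M=\Gamma\backslash X$ is an arbitrary hyperbolic $3$-manifold, and we identify forms on $M$ with their lifts.

Let $\cZ$ be the separable Fr\'echet space of closed and coclosed real $1$-forms on $X$, with the topology of locally uniform convergence. Elliptic estimates bound the $C^1$-norm of $\alpha\in\cZ$ on a ball by its $L^2$-norm on a larger ball. Hence a family of probability measures on $\cZ$ is tight if $\sup_x\E|\alpha_x|^2$ is bounded over the family.

\begin{defi}
If $\alpha$ is the harmonic representative of $\phi\in H^1(M)$, then $\mu_\phi$ is the law of $g^{-1}\alpha\in\cZ$, where $g$ is uniformly distributed in $\Gamma\backslash G$.
\end{defi}

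This measure is $G$-invariant, and its second moment at each point is $\|\phi\|_{L^2}^2/\vol(M)$. From \cite[Lemma 3.1 and Theorem 3.2]{BD} we need
\begin{equation}\label{l1}
\pi\|\phi\|_{Th}\le\inf_{f\in C^\infty(M)}\int_M|\alpha+df|\le2\pi\|\phi\|_{Th}.
\end{equation}
Fix a smooth kernel $\rho_x(y)\ge0$ that depends only on $d(x,y)$, vanishes for $d(x,y)\ge1$, is positive on the diagonal, and has integral one in each variable.

\subsection{The Gaussian wave}\label{wave}
We recall Matsushima's formula \cite[Chapter VII]{BW}. The group $G$ has a unique irreducible unitary representation $\sigma_\infty$ with nonzero relative Lie algebra cohomology in degree one, and it is tempered. There is an equivariant, fiberwise linear map $\xi\mapsto v_\xi$ from $TX$ to the smooth vectors of $\sigma_\infty$, with $\|v_\xi\|^2=|\xi|^2/3$. The complex harmonic $1$-forms $\alpha$ on $M$ correspond bijectively to the maps $\iota\in\mathrm{Hom}_G(\sigma_\infty,L^2(\Gamma\backslash G))$, through
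\[
\alpha(g\xi)=(\iota v_\xi)(g).
\]
When $\Gamma\backslash G$ is given its probability measure, $\iota$ is isometric exactly when $|\alpha|^2$ has mean one.

It follows that all the measures $\mu_\phi$ with $\|\phi\|^2_{L^2}=\vol(M)$ have the same covariance
\[
\beta(\xi,\zeta)=\langle v_\xi,v_\zeta\rangle .
\]
They have mean zero, since $X$ has no nonzero invariant $1$-form.

\begin{defi}
The Gaussian wave $\mu_*$ is the centered Gaussian measure on $\cZ$ with covariance $\beta$.
\end{defi}

It exists by tightness and the central limit theorem, applied to independent samples of any such $\mu_\phi$. It is $G$-invariant. Since the matrix coefficients of $\sigma_\infty$ vanish at infinity, it is mixing, and hence ergodic.

\section{Measure Chains and the Thurston Norm}\label{thurston}
\subsection{Chains of bounded size}
A \emph{$k$-chain of size $r$} is a signed Radon measure on $X^{k+1}$ supported on tuples $x=(x_0,\dots,x_k)$ of diameter at most $r$. All chains below have finite size. The boundary $\partial$ is the alternating sum of the pushforwards that forget one vertex. We identify an absolutely continuous chain with its density.

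If $c$ is $\Gamma$-invariant, let $\|c\|$ be its total variation on $\Gamma\backslash X^{k+1}$. For any chain put $\mass(c)=\int\rho_o(x_0)\,d|c|$. Unfolding gives, for invariant $c$,
\begin{equation}\label{unfold}
\|c\|=\int_{\Gamma\backslash G}\mass(g^{-1}c)\,dg.
\end{equation}

We use three $G$-equivariant operators.
\begin{enumerate}
\item For a chain $c$, the current $Ic$ is the $c$-average of integration over straight simplices. Its mass on $M$ is at most $C(r)\|c\|$.
\item For a $k$-current $T$ of locally finite mass, the chain $JT$ has density
\[
T(\rho_{x_0}\,d\rho_{x_1}\wedge\dots\wedge d\rho_{x_k}).
\]
It has size $2$, and $\|JT\|$ is at most a constant times the mass of $T$ on $M$.
\item The smoothing $S$ replaces a tuple $x$ by the probability measure $\prod_i\rho_{x_i}(y_i)\,dy_i$. Thus $\|Sc\|\le\|c\|$. The $C^1$-norm of $Sc$ on a compact set is controlled by the total variation of $c$ on a larger compact set.
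\end{enumerate}
The constants do not depend on $M$. All three operators commute with $\partial$. For $J$, forgetting a vertex other than $x_0$ gives zero, because $\int d\rho_x\,dx=0$. Forgetting $x_0$ gives $T(d\rho_{x_1}\wedge\dots\wedge d\rho_{x_k})$, which is the density of $J\partial T$.

\begin{lem}\label{homotopy}
Let $A$ be $JI$ or $S$, and let $c$ be an invariant $2$-cycle of size $r$. Then $Ac-c=\partial Hc$, where $Hc$ is invariant, has size $r+2$, and satisfies $\|Hc\|\le C(r)\|c\|$.
\end{lem}
\begin{proof}
Write $x_0*{}$ for the operation of inserting $x_0$ as a first vertex. Define $H$ on tuples by induction on the degree:
\[
Hx=x_0*(Ax-x-H\partial x).
\]
The chain in parentheses has total mass zero in degree $0$, and by induction it is a cycle in higher degrees. Hence $\partial Hx=Ax-x-H\partial x$. The vertices of $Hx$ lie within distance $1$ of the convex hull of $x$, and its total variation is bounded in terms of $r$. Now integrate against $c$.
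\end{proof}

For $\alpha\in\cZ$ let $T_\alpha$ be the closed $2$-current $\omega\mapsto\int\alpha\wedge\omega$. If $\alpha$ represents $\phi\in H^1(M)$, we say that an invariant $2$-cycle $c$ is \emph{dual} to $\phi$ when $Ic$ is homologous to $T_\alpha$ in $M$.

\begin{lem}\label{efficient}
Every cycle $c$ dual to $\phi$ satisfies $\|c\|\ge2\|\phi\|_{Th}$. For each $\epsilon>0$ there is $r$, independent of $M$ and $\phi$, such that some dual cycle of size $r$ satisfies $\|c\|\le(2+\epsilon)\|\phi\|_{Th}$.
\end{lem}
\begin{proof}
Choose a $\Gamma$-equivariant Borel map $X\to\Gamma o$ of bounded displacement, and apply it to all vertices. This turns $c$ into a finite real cycle of straight triangles in $M$, with $\ell^1$-norm at most $\|c\|$. The construction in Lemma \ref{homotopy} shows that the homology class is unchanged. The Gromov norm of this class is $2\|\phi\|_{Th}$ by \cite[Corollary 6.18]{Ga}. This proves the first claim.

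The Thurston ball is a rational polytope. So every class is a nonnegative combination of integral classes in a cone on which the norm is linear, and it suffices to prove the second claim for integral $\phi$. Take a norm-minimizing surface whose components are incompressible and have genus at least two. Each component $\Sigma$ is homotopic to a pleated surface, which is a $1$-Lipschitz map from a hyperbolic metric on $\Sigma$ \cite[Chapter 8]{Th1}.

Fix a positively oriented triangle $\Delta\subset\mathbb{H}^2$ of area $a\ge2\pi/(2+\epsilon)$. Let $r$ be its diameter and $\bar\Delta$ its mirror image. The smeared chain
\[
\frac1{2a}\int_{\mathrm{PSL}_2(\R)}(\delta_{g\Delta}-\delta_{g\bar\Delta})\,dg,
\]
with Haar measure normalized by area, is a fundamental cycle of $\Sigma$ of total variation $2\pi|\chi(\Sigma)|/a$ \cite[Chapter 6]{Th1}. Map its vertices by the lifts of the pleated surface. This increases neither the size nor the total variation. The geodesic homotopy from the image of each triangle to the straight triangle with the same vertices respects faces, so the resulting cycle is homologous to $\Sigma$. Finally, sum over the components.
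\end{proof}

\subsection{Correcting the harmonic cycle}
Define the \emph{harmonic cycle} $z(\alpha)=SJT_\alpha$. Its density depends continuously, linearly and equivariantly on $\alpha\in\cZ$, and involves only the values of $\alpha$ at bounded distance. We now show that a correction of controlled mass makes it nearly optimal.

\begin{prop}\label{correct}
Let $\alpha$ be the harmonic representative of $\phi\in H^1(M)$.
\begin{enumerate}
\item[(a)] For $\epsilon,h>0$ there are $r$ and $C$ such that, if $h(M)\ge h$, then some invariant $3$-chain $w$ of size $r$ satisfies
\[
\|w\|\le C\int_M|\alpha|,\qquad\|z(\alpha)+\partial Sw\|\le(2+\epsilon)\|\phi\|_{Th}.
\]
\item[(b)] Every invariant $3$-chain $w$ satisfies $\|z(\alpha)+\partial w\|\ge2\|\phi\|_{Th}$.
\end{enumerate}
\end{prop}
\begin{proof}
Take the cycle $c$ from Lemma \ref{efficient}. By \eqref{l1}, we have $\|c\|\le C\int_M|\alpha|$. Hence $T=Ic-T_\alpha$ is a null-homologous current of mass at most $C\int_M|\alpha|$. It has codimension one, so $T=\partial U$, where $U$ is given by a function $f$ of bounded variation on $M$, and $\int|df|$ is the mass of $T$. Subtract a median from $f$. The coarea formula and the definition of $h(M)$ then give $\int|f|\le h^{-1}\int|df|$.

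Lemma \ref{homotopy} with $A=JI$ yields
\[
c=JIc-\partial Hc=JT_\alpha+\partial(JU-Hc).
\]
Put $w=JU-Hc$. Then $z(\alpha)+\partial Sw=Sc$, which proves (a). By Lemma \ref{homotopy} with $A=S$, the cycle $Sc$ is dual to $\phi$. So $z(\alpha)$ is dual to $\phi$ as well, and (b) follows from Lemma \ref{efficient}.
\end{proof}

\subsection{The local formula and the proof of continuity}
A \emph{local rule} is a finite sum $u(\alpha)=\sum_if_i(\alpha)u_i$. Here $u_i\in C_c(X^4)$, and each $f_i$ is a bounded continuous function of the restriction of $\alpha\in\cZ$ to a ball. It determines an equivariant correction and a density:
\begin{equation}\label{rule}
w_u(\alpha)=\int_Gg\cdot u(g^{-1}\alpha)\,dg,\qquad\Phi_u(\alpha)=\tfrac12\mass\big(z(\alpha)+\partial w_u(\alpha)\big).
\end{equation}
The function $\Phi_u$ is continuous, depends only on the restriction of $\alpha$ to some ball $B$, and is at most $C_u(1+\int_B|\alpha|)$.

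\begin{defi}
For a $G$-invariant probability measure $\mu$ on $\cZ$, put $\cN(\mu)=\inf_u\int\Phi_u\,d\mu$, where $u$ ranges over local rules.
\end{defi}

\begin{proof}[Proof of Theorem \ref{cont}]
Write $V_n=\vol(M_n)$ and $N_n=\|\phi_n\|_{Th}/V_n$. Let $\alpha_n$ be the harmonic representative of $\phi_n$.

\emph{Upper bound.} Proposition \ref{correct}(b) and \eqref{unfold} give $N_n\le\int\Phi_u\,d\mu_{\phi_n}$ for each $u$. The second moments of $\Phi_u$ are bounded, so these integrals converge to $\int\Phi_u\,d\mu$. Thus $\limsup N_n\le\cN(\mu)$.

\emph{Lower bound.} Pass to a subsequence along which $N_n$ tends to its lower limit $N$. Fix $\epsilon>0$, and take $w_n$ from Proposition \ref{correct}(a). These chains have a common size, and $\|w_n\|=O(V_n)$. For uniformly random $g$, the expected $C^1$-norm of $g^{-1}Sw_n$ on each compact set is therefore bounded. So the pairs $(g^{-1}\alpha_n,g^{-1}Sw_n)$ are tight in $\cZ\times C(X^4)$.

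Let $(\alpha,w)$ be a subsequential limit in law. Its law is $G$-invariant, $\alpha$ has law $\mu$, and $w$ has bounded size. By Fatou's lemma,
\[
\E\,\mass(w)<\infty,\qquad\E\,\mass(z(\alpha)+\partial w)\le(2+\epsilon)N.
\]
By invariance, $\E\int_Q|w|<\infty$ for every compact set $Q$. We may thus form the conditional expectation $\bar w(\alpha)=\E[w\mid\alpha]$. For each $g$ it satisfies $\bar w(g\alpha)=g\bar w(\alpha)$ almost surely. Jensen's inequality gives
\begin{equation}\label{jensen}
\E\,\mass(z(\alpha)+\partial\bar w(\alpha))\le(2+\epsilon)N.
\end{equation}

It remains to approximate $\bar w$ using local rules. The integral in \eqref{rule} makes sense for every $u\in L^1(\mu\otimes dx)$, and $\partial w_u=w_{\partial u}$. Since $\mu$ is invariant and $\int_G\rho_o(gy)\,dg=1$ for all $y\in X$, Fubini's theorem gives
\begin{equation}\label{lip}
\E\,\mass(\partial w_u)\le\|\partial u\|_{L^1}\le4\|u\|_{L^1}.
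\end{equation}
The function $u_0(\alpha)(x)=\rho_o(x_0)\bar w(\alpha)(x)$ is integrable, and $w_{u_0}=\bar w$ by equivariance. Local rules are dense in $L^1(\mu\otimes dx)$. So \eqref{jensen} and \eqref{lip} give $2\cN(\mu)\le(2+\epsilon)N$. Now let $\epsilon\to0$.

\emph{Positivity.} Suppose that $N_n\to0$. By \eqref{l1} there are functions $f_n$ on $M_n$ with $\int|\alpha_n+df_n|=o(V_n)$. After subtracting medians we have $\int|f_n|=O(V_n)$, by the Cheeger bound. Write $\alpha_n=dy_n$ on $X$. The function $y_n$ is harmonic, so it equals its convolution $\rho*y_n$. The Poincar\'e inequality gives
\[
|\alpha_n+d(\rho*f_n)|(x)=|d(\rho*(y_n+f_n))|(x)\le C\int_{B(x,1)}|\alpha_n+df_n|.
\]
As before, the random translates of $(\alpha_n,\rho*f_n)$ are tight, now in $\cZ\times C^1(X)$. A limit $(\alpha,f)$ has invariant law and satisfies $\alpha=-df$ and $\E|f(o)|<\infty$. In particular $f$ is harmonic, so
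\[
|f(o)-t|\le\int\rho_o\,|f-t|\qquad\text{for all }t\in\mathbb{Q}.
\]
The two sides have the same expectation, so they are almost surely equal. Hence $f-t$ does not change sign on the support of $\rho_o$, for any rational $t$. So $f$ is constant near $o$, hence everywhere, and $\alpha=0$.
\end{proof}

Compactness makes the formula uniform in the manifold.

\begin{cor}
For $\epsilon,h>0$ there are finitely many local rules $u_i$ with the following property. Whenever $h(M)\ge h$ and $\|\phi\|_{L^2}^2=\vol(M)$,
\[
0\le\min_i\int_{\Gamma\backslash G}\Phi_{u_i}(g^{-1}\alpha)\,dg-\|\phi\|_{Th}\le\epsilon\vol(M).
\]
\end{cor}
\begin{proof}
These measures $\mu_\phi$ have compact closure. For $\mu$ in the closure, choose $u$ with $\int\Phi_u\,d\mu<\cN(\mu)+\epsilon$. By Theorem \ref{cont}, this rule works for all such $\mu_\phi$ in a neighborhood of $\mu$. Take a finite subcover.
\end{proof}

\section{Automorphic Forms and the Bergman Kernel}
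We return to the congruence tower of Section \ref{towers}. Let $q=|\oo/\p|$, and let $\varpi$ be a uniformizer. Let $K(n)\subset K_\p$ be the principal congruence subgroup, and put $K_n=K(n)\prod_{v\ne\p}K_v$. We assume $n\ge2$. Implied constants may depend on the tower, on the fixed test vectors below, and on $\epsilon$. They never depend on $n$ or on the varying representation $\sigma$.

\subsection{Decomposing the kernel}
For $v,v'\in\sigma_\infty$, let
\[
\beta_n^{v,v'}=\frac1{b_n}\sum_i(\iota_iv)\,\overline{(\iota_iv')},
\]
where $\iota_i$ corresponds to $\alpha_i$ as in Section \ref{wave}. Thus $\beta_n(g\xi,g\zeta)=\beta_n^{v_\xi,v_\zeta}(g)$. Since $\Gamma_n$ is normal in $\Gamma$, these are functions on the fixed compact manifold $\Gamma\backslash G$, which we now give its probability measure. They have mean $\langle v,v'\rangle$ and $L^1$-norm at most $\|v\|\|v'\|$.

For smooth $v,v'$, their derivatives are sums of functions of the same kind. So the sequence is precompact in $C(\Gamma\backslash G)$, by the Sobolev inequality. To prove Theorem \ref{kazhdan} it therefore suffices to show that
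\begin{equation}\label{goal}
\int_{\Gamma\backslash G}\beta_n^{v,v'}\psi\longrightarrow0
\end{equation}
for $\mathrm{SO}(3)$-finite unit vectors $v,v'$, and for a set of functions $\psi$ whose span is dense among the $L^2$ functions of mean zero.

Let $[\G]=\G(F)\backslash\G(\A)$, and let $G_c$ be the product of the compact groups at the real places. The space $[\G]/KG_c$ is a finite union of $G$-orbits, one of which is $\Gamma\backslash G$. By strong approximation, the indicator function of that orbit is
\[
\mathbf{1}_0=\frac1{|\cX|}\sum_{\chi\in\cX}\chi,
\]
where $\cX$ is the finite group of automorphic characters trivial on $K$. A function of mean zero on $\Gamma\backslash G$, extended by zero, is orthogonal to all automorphic characters. We may therefore take $\psi$ to be the restriction of a $KG_c$-invariant, $\mathrm{SO}(3)$-finite pure tensor in an infinite-dimensional automorphic representation $\tau$. We fix $v$, $v'$ and $\psi$.

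Consider the automorphic representations $\sigma=\sigma_\infty\otimes\sigma_f\subset L^2([\G])$ that are trivial on $G_c$. Each occurs once. For an orthonormal basis $f_j$ of $\sigma_f^{K_n}$ put
\[
\cB_\sigma=\sum_j(v\otimes f_j)\,\overline{(v'\otimes f_j)},\qquad d_\sigma=\sum_j\int_{[\G]}\mathbf{1}_0\,|v\otimes f_j|^2.
\]
Let $\cF_n$ be the finite set of $\sigma$ with $d_\sigma>0$. The function $\cB_\sigma$ is $K$-invariant, and the restriction of $\sum_\sigma\cB_\sigma$ to $\Gamma\backslash G$ is a multiple of $\beta_n^{v,v'}$. Taking $v=v'$ and integrating identifies the multiple, and gives
\begin{equation}\label{ratio}
\int_{\Gamma\backslash G}\beta_n^{v,v'}\psi=\frac{\sum_{\sigma\in\cF_n}\int_{[\G]}\mathbf{1}_0\,\psi\,\cB_\sigma}{\sum_{\sigma\in\cF_n}d_\sigma}.
\end{equation}
The denominator is $b_n$ times the number of orbits of level $K_n$ above $\Gamma\backslash G$. This number is $1$ or $2$, again by strong approximation.

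\begin{lem}\label{dimension}
Every $\sigma\in\cF_n$ satisfies $d_\sigma\gg q^n$. In particular, $b_n\gg q^n\asymp\vol(M_n)^{1/3}$ for large $n$.
\end{lem}
\begin{proof}
Multiplication by $\chi\in\cX$ either preserves $\sigma$ or carries it to an orthogonal subspace. So the compression of $\mathbf{1}_0$ to $\sigma$ is a projection times a scalar that is at least $1/|\cX|$. Its range is $\sigma_\infty\otimes U$, where $U$ is invariant under $K$ and $\mathrm{SL}_2(F_\p)$. We have $U^{K_n}\neq0$, and we must bound its dimension from below.

Let $t=\diag(\varpi,\varpi^{-1})$, and write $\mathsf{n}(x)$ for the upper unipotent matrix with entry $x$. Take a nonzero $f\in U^{K_n}$. If $t^if$ were fixed by $K(n)$ for all $i\ge0$, then $f$ would be fixed by $\mathsf{n}(F_\p)$ and by an open subgroup, hence by $\mathrm{SL}_2(F_\p)$. This is impossible, because $\sigma_\p$ is infinite-dimensional.

We may thus assume that $tf$ is not fixed by $K(n)$. It is still fixed by the lower triangular part of $K(n)$, so $f$ is not fixed by $\mathsf{n}(\p^{n-2})$. Consequently some character of $\mathsf{n}(\oo)$ that is nontrivial on $\mathsf{n}(\p^{n-2})$ occurs in $U^{K_n}$. So do its conjugates under $\diag(\oo^\times,1)$, and there are at least $(q-1)q^{n-2}$ of them.
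\end{proof}

\subsection{Conductors and Galois conjugates}
Write $a(\cdot)$ for conductor exponents, and define $m=m(\sigma)$ by $a(\Ad\sigma_\p)=2m$. Since $q$ is odd, the classification in \cite{BH} leaves three cases.
\begin{enumerate}
\item The representation $\sigma_\p$ is induced from characters $\nu,\nu^{-1}$ of $E^\times$, where $E=F_\p$. Then $m=a(\nu^2)$.
\item It is a twist of the Steinberg representation. Then $m=1$.
\item It is supercuspidal, with parameter $\mathrm{Ind}\,\nu$. Here $E/F_\p$ is quadratic, and $\nu$ is a character of $E^\times$ whose conjugate over $F_\p$ is $\nu^{-1}$. The adjoint parameter is $\eta_{E/F_\p}\oplus\mathrm{Ind}\,\nu^2$. Thus $2m=2a(\nu^2)$ if $E$ is unramified, and $2m=a(\nu^2)+2$ otherwise.
\end{enumerate}
We extend characters of $\oo^\times$ to $F_\p^\times$ by sending $\varpi$ to $1$.

\begin{lem}\label{twists}
The number of characters $\chi$ of $\oo^\times$ with $a(\sigma_\p\otimes\chi)=s$ is $O(\min\{q^{s/2},q^{s-m}\})$.
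\end{lem}
\begin{proof}
In the first case $s=a(\chi\nu)+a(\chi\nu^{-1})$. The larger summand is at least $m$, so the smaller is at most $\min\{s/2,s-m\}$. This gives the bound.

In the other two cases the central character $\chi^2$ of the twist has conductor exponent at most $s/2$, which leaves $O(q^{s/2})$ choices. It remains to check that $s\ge2m-1$. This is clear in the second case. In the third, $\nu^2$ is the ratio of $\nu\cdot(\chi\circ N_{E/F_\p})$ to its conjugate. Hence $s\ge a(\mathrm{Ind}\,\nu^2)\ge2m-1$.
\end{proof}

\begin{lem}\label{galois}
There is $c_0>0$ such that $|\cF_n|\gg q^{c_0n}$ whenever some $\sigma\in\cF_n$ has $m(\sigma)>n/2$.
\end{lem}
\begin{proof}
By Matsushima's formula, $\bigoplus_\sigma\sigma_f^{K_n}$ is the first cohomology, with complex coefficients, of the locally symmetric space of level $K_n$. The group $\mathrm{Aut}(\C)$ acts on it through the coefficients. This action commutes with Hecke correspondences and with restriction to $M_n$, so it permutes $\cF_n$. The local Langlands correspondence commutes with $\mathrm{Aut}(\C)$ up to an unramified twist \cite[\S35]{BH}.

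Since $m\ge2$, we are in the first or third case, and $a(\nu)\ge m$. On the inertia group of $E$ the parameter is $\nu\oplus\nu^{-1}$. Let $p$ be the residue characteristic, and let $p^s$ be the order of $\nu$ on $1+\p_E$. Then $\sigma$ has at least $(p-1)p^{s-1}/2$ distinct conjugates.

Let $e\le2[F:\mathbb{Q}]$ be the absolute ramification index of $E$. For $i>e$, the $p$-th power map sends $1+\p_E^i$ onto $1+\p_E^{i+e}$. Therefore $n/2<a(\nu)\le(s+1)e+1$, which proves the lemma.
\end{proof}

\subsection{The local integral}
We use the bound $\theta=7/64$ toward the Ramanujan conjecture for $\mathrm{GL}_2$ over $F$ \cite{BB}. It applies to $\G$ by the Jacquet--Langlands correspondence. Since $\theta<1/8$, the spherical function $\varphi$ of $\tau_\p$ satisfies $|\varphi(t_j)|\ll q^{-3j/8}$, where $t_j=\diag(\varpi^{-j},1)$ and $j\geq0$.

\begin{lem}\label{local}
Let $\sigma\in\cF_n$, and let $P$ be the orthogonal projection onto $\sigma_\p^{K(n)}$. Then $m\le n$, the rank of $P$ is $O(nq^n)$, and
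\[
\int_{\mathrm{PGL}_2(F_\p)}\|P\sigma_\p(g)P\|_{HS}^2\,|\varphi(g)|\,dg\ll n\,q^{n+(n-m)/4}.
\]
\end{lem}
\begin{proof}
The integrand is bi-invariant under $K_\p$, and $K_\p t_jK_\p$ has volume $O(q^j)$. So we must estimate $\|Pt_jP\|_{HS}$. For this we may conjugate $K(n)$ by $t_n$. The conjugate consists of the classes of matrices $\left(\begin{smallmatrix}x&y\\z&w\end{smallmatrix}\right)\in\mathrm{GL}_2(\oo)$ with $z\in\p^{2n}$ and $x\equiv w\bmod\p^n$.

Its space of fixed vectors is an orthogonal sum of spaces $W_\chi$, indexed by the characters of $(\oo/\p^n)^\times$. Twisting by $\chi$ identifies $W_\chi$ with the $K_1(\p^{2n})$-fixed vectors of $\sigma_\p\otimes\chi$. Put $r_\chi=2n-a(\sigma_\p\otimes\chi)$. By Casselman's theory of newvectors \cite{Ca}, $W_\chi$ vanishes if $r_\chi<0$. Otherwise it is spanned by $r_\chi+1$ translates of the newvector. This gives the bound on the rank. In the second and third cases it also gives $2m-1\le2n$. In the first case, the existence of a $K(n)$-fixed vector forces $a(\nu)\le n$. So $m\le n$ in every case.

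In the Kirillov model, which lies in $L^2(F_\p^\times)$, the elements of $W_\chi$ are the functions $\chi(y)^{-1}f(\ord y)$ with
\[
\sum_if(i)Z^i=\frac{Q(Z)}{(1-\lambda_1Z)(1-\lambda_2Z)}.
\]
Here $Q$ is a polynomial of degree at most $r_\chi$. The numbers $\lambda_i$ come from the $L$-factor of $\sigma_\p\otimes\chi$, and satisfy $|\lambda_i|\le q^{\theta-1/2}$. Thus $f$ vanishes at negative integers and obeys a two-term recurrence beyond $r_\chi$. It follows that
\[
|f(r_\chi+i)|\ll q^{-3i/8}\|f\|_2\qquad(i\ge0).
\]
The range of $t_jP$ consists of functions supported in $\{\ord y\ge j\}$. Summing the squared norms of these tails over orthonormal bases of the $W_\chi$, we get
\[
\|Pt_jP\|_{HS}^2\le\|P\,\mathbf{1}_{\ord y\ge j}\|_{HS}^2\ll n\sum_{r_\chi\ge0}\min\{1,q^{-3(j-r_\chi)/4}\}.
\]
Multiply by $q^{j}q^{-3j/8}$ and sum over $j$. By Lemma \ref{twists}, the integral is
\[
\ll n\sum_{r_\chi\ge0}q^{5r_\chi/8}\ll n\sum_{s\ge0}q^{5(2n-s)/8}\min\{q^{s/2},q^{s-m}\}.
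\]
The last sum is dominated by its term $s=2m$, which is $q^{n+(n-m)/4}$.
\end{proof}

\subsection{Convergence of the kernel}
We state the global results that we need. All $L$-functions refer to Jacquet--Langlands transfers, and $C(\cdot)$ is the analytic conductor. The adjoint lift $\Ad\sigma$ is automorphic on $\mathrm{GL}_3$, and it is cuspidal unless $\sigma$ is dihedral \cite{GJ}. Let $\Sigma$ consist of $\p$, the infinite places, and the primes that are not good.

\begin{enumerate}
\item[(A)] (Ichino \cite[Theorem 1.1]{Ich}.) If $W\in\sigma\otimes\bar\sigma\otimes\tau$ is spherical outside $\Sigma$, then its integral over the diagonal satisfies
\[
\Big|\int_{[\G]}W\Big|^2=C_\Sigma\,\frac{L^\Sigma(\frac12,\Ad\sigma\times\tau)\,L^\Sigma(\frac12,\tau)}{L^\Sigma(1,\Ad\sigma)^2\,L^\Sigma(1,\Ad\tau)}\int_{\G(F_\Sigma)}\langle gW,W\rangle\,dg.
\]
\item[(B)] We have $L(1,\Ad\sigma)\gg C(\sigma)^{-\epsilon}$; see \cite{HL} and \cite[\S2.2]{MV}. We also have the convexity bound $L(\frac12,\Ad\sigma\times\tau)\ll C(\Ad\sigma\times\tau)^{1/4+\epsilon}$.
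\item[(C)] (Michel and Venkatesh \cite[Theorem 1.2]{MV}.) There is $\delta>0$ such that, for fixed $\tau$, all unitary generic automorphic representations $\sigma'$ of $\mathrm{GL}_2$ satisfy $L(\frac12,\sigma'\times\tau)\ll C(\sigma'\times\tau)^{1/4-\delta}$.
\item[(D)] (Humphries and Thorner \cite[Theorem 2.1]{HT}.) For fixed $\tau$ and each $c>0$ there is $\delta>0$ with the following property. Among the cuspidal representations $\Pi$ of $\mathrm{PGL}_3$ with $C(\Pi)\le Q$, all but $O(Q^c)$ satisfy $|L(\frac12,\Pi\times\tau)|\le C(\Pi\times\tau)^{1/4-\delta}$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{kazhdan}]
Apply (A) to $W=\sum_j(v\otimes f_j)\otimes\overline{(v'\otimes f_j)}\otimes\psi$, which factors over the places. The archimedean local integrals do not depend on $\sigma$. At the finite places of $\Sigma$ other than $\p$, the spaces $\sigma_v^{K_v}$ have bounded dimension \cite{Be}. The local integrals there are uniformly bounded, by the decay of matrix coefficients and the inequality $3\theta<1/2$. The same inequality shows that the omitted finite Euler factors are bounded above and below. The integral at $\p$ is bounded by Lemma \ref{local}. Using (B), we obtain
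\begin{equation}\label{period}
\Big|\int_{[\G]}\psi\,\cB_\sigma\Big|^2\ll q^{\epsilon n}\,q^{n+(n-m)/4}\,\big|L(\tfrac12,\Ad\sigma\times\tau)\big|.
\end{equation}
Also $C(\Ad\sigma)\asymp q^{2m}$ and $C(\Ad\sigma\times\tau)\asymp q^{4m}$. We now distinguish three cases.

If $m\le n/2$, convexity bounds \eqref{period} by $O(q^{2n-3n/8+\epsilon n})$.

Suppose that $m>n/2$ and $\sigma$ is dihedral. Then $\Ad\sigma$ is the isobaric sum of a representation of $\mathrm{GL}_2$ and a quadratic character unramified outside $\Sigma$. There are finitely many such characters. So (C) bounds \eqref{period} by $O(q^{2n-2\delta n+\epsilon n})$.

Suppose that $m>n/2$ and $\sigma$ is not dihedral. Apply (D) with $Q\asymp q^{2n}$ and $c=c_0/4$. We get a bound of the same form, except for $O(q^{c_0n/2})$ possible lifts $\Ad\sigma$. The lift determines $\sigma$ up to a twist \cite[Theorem 4.1.2]{Ra}. The twist is quadratic and unramified outside $\Sigma$, so each lift comes from $O(1)$ members of $\cF_n$.

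The function $\mathbf{1}_0\psi$ is the average of the finitely many functions $\chi\psi$ with $\chi\in\cX$, and the argument applies to each of them. Taking $\epsilon$ small, we find $\delta'>0$ and a set $\mathcal{E}_n\subset\cF_n$ such that
\[
\int_{[\G]}\mathbf{1}_0\,\psi\,\cB_\sigma\ll q^{(1-\delta')n}\qquad\text{for }\sigma\in\cF_n\setminus\mathcal{E}_n.
\]
Here $|\mathcal{E}_n|\ll q^{c_0n/2}$, and every member of $\mathcal{E}_n$ has $m>n/2$. If $\mathcal{E}_n$ is nonempty, Lemma \ref{galois} applies. So $|\mathcal{E}_n|/|\cF_n|\ll q^{-c_0n/2}$ in all cases.

For $\sigma\in\mathcal{E}_n$ we use the trivial bound $\|\psi\|_\infty\dim\sigma_f^{K_n}\ll nq^n$. Lemma \ref{dimension} now shows that \eqref{ratio} is
\[
O\big(q^{-\delta'n}+nq^{-c_0n/2}\big).
\]
This proves \eqref{goal}. The statement about metrics follows because $\beta(\xi,\xi)=|\xi|^2/3$.
\end{proof}

\section{The Universal Constant, Main Theorem and Questions}
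\subsection{Proof of the main theorem}
We define
\[
\kappa=\pi\,\cN(\mu_*).
\]
This definition involves only $\mathbb{H}^3$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z_i$ be independent standard Gaussian variables, and let $\phi\in H^1(M_n)$ be the class of $\alpha=b_n^{-1/2}\sum_iZ_i\alpha_i$. The direction of $\phi$ has law $\mathbb{P}_n$. Since $b_n\to\infty$, we have $\|\phi\|^2_{L^2}/\vol(M_n)\to1$ in probability.

The averaged measure $\E\mu_\phi$ is a mixture, over $g$, of the centered Gaussian measures with covariances $\beta_n(g\xi,g\zeta)$. By Theorem \ref{kazhdan} and tightness, $\E\mu_\phi\to\mu_*$. The laws of the random measures $\mu_\phi$ are therefore tight. Any limit is a probability distribution on $G$-invariant measures with barycenter $\mu_*$. Since $\mu_*$ is ergodic, this distribution is the point mass at $\mu_*$. Hence $\mu_\phi\to\mu_*$ in probability.

The bound of \cite{BB} at the complex place gives a uniform spectral gap for the Laplacian on functions on $M_n$. By Buser's inequality \cite{Bu}, $\inf h(M_n)>0$. Theorem \ref{cont} now shows that $\kappa>0$ and that
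\[
\frac{\pi\|\phi\|_{Th}}{\vol(M_n)}\to\kappa,\qquad D(\phi)\to\kappa\qquad\text{in probability.}
\]
By \eqref{l1}, the first quantity is at most the mean of $|\alpha|$. The expectation of this mean tends to the expected length of a Gaussian vector in $\R^3$ with covariance $\frac13\mathrm{Id}$, which is $\sqrt{8/(3\pi)}$. This gives the upper bound for $\kappa$.

Finally, \eqref{bd} and the triangle inequality show that $D$ is $1$-Lipschitz on the unit sphere. By L\'evy's inequality (see \cite{FLM}), it differs from its median by more than $\epsilon/2$ on a set of measure at most $2e^{-(b_n-2)\epsilon^2/8}$. The median tends to $\kappa$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{faces}]
Both deductions follow Figiel, Lindenstrauss and Milman \cite{FLM}. On the unit sphere, $D$ is a maximum of linear functionals, one for each top-dimensional face. Each functional has norm at most one, by \eqref{bd}. So it exceeds $\kappa-\epsilon$ on a cap of measure at most $e^{-(\kappa-\epsilon)^2b_n/2}$. For large $n$ these caps cover at least half of the sphere, which gives the first claim.

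For the second, assume $\epsilon<1$ and take an $\epsilon/2$-net of at most $(6/\epsilon)^k$ points in the unit sphere of a $k$-dimensional subspace. Rotate it at random. If $k$ is at most a small multiple of $b_n$, then Theorem \ref{main} shows that, with positive probability, $|D-\kappa|\le\epsilon/2$ at every point of the net. The Lipschitz bound finishes the proof.
\end{proof}

\subsection{Sharpness and further questions}
Theorem \ref{main} shows that the left-hand inequality of \eqref{bd} has the correct order of magnitude for a typical class in a congruence tower. For such a class it misses equality by more than $7\%$, in contrast with the examples of Dunfield and Hirani.

\begin{question}
What is the value of $\kappa$?
\end{question}

Individual Hecke eigenclasses lie outside the reach of Theorem \ref{main}. Theorem \ref{cont} reduces the problem for them to a question about random waves, of the kind raised in \cite{ABL}.

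\begin{question}
For which sequences of normalized Hecke eigenclasses does $\mu_{\phi_n}$ converge to $\mu_*$?
\end{question}

For every such sequence in congruence covers, $D(\phi_n)\to\kappa$. Two restrictions in our proof also remain. Lemma \ref{galois} needs deep ramification, and the reduction to \eqref{goal} needs compactness.

\begin{question}
Does Theorem \ref{main} hold, with the same constant, for principal congruence covers of growing prime level? Does it hold for the $L^2$ harmonic forms on cusped congruence manifolds, in the setting of \cite{Han}?
\end{question}

\end{document}
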